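\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm}

\let\ge\geqslant
\let\le\leqslant
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bt}{b_1^{(2)}}
\DeclareMathOperator{\tr}{tr}

\newtheorem*{lemma0}{Lemma 0}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title{Products of sets and the first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an inverse theorem for products of sets in arbitrary groups. If the equation $ab=c$ has $\sqrt{K|A||B||C|}$ solutions in $A\times B\times C$, then $(1-\varepsilon)K$ elements of $A$ lie in a coset of a subgroup on which the first $\ell^2$-cohomology of the group has dimension $O_\varepsilon(1/K)$. Examples show that neither estimate can be improved. We also prove a version for cost, and deduce sharp bounds for product sets and convolution operators and a criterion for rapid decay.
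\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Throughout, $G$ is a finitely generated group with identity $e$; $A$, $B$, $C$, $S$ are finite nonempty subsets of $G$; $H_S=\langle SS^{-1}\rangle$ is the smallest subgroup with a right coset containing $S$; $\lambda$ is the left regular representation; $\bt$ is the first $\ell^2$-Betti number; $T(A,B,C)$ is the number of solutions of $ab=c$ in $A\times B\times C$; and
$$
K(A,B,C)=\frac{T(A,B,C)^2}{|A||B||C|}.
$$
Thus $K(A,B,C)\le|A|$ and $K(A,B,AB)=|A||B|/|AB|$. For a finitely generated subgroup $H$, we write $\beta_G(H)$ for the von Neumann dimension of the closure of the image of the restriction map $H^1(G,\ell^2G)\to\overline H{}^1(H,\ell^2G)$; an explicit formula is given in Section~2. We have $\beta_G(H)\le\bt(H)$ and $\beta_G(G)=\bt(G)$. The constants implied by $O(\cdot)$ are absolute.

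\smallskip

Improving an estimate of Chang \cite{Chang}, Razborov \cite{Razborov} showed that $|A^3|\ge|A|^2/(\log|A|)^{O(1)}$ when $A$ generates a nonabelian free group. Safin \cite{Safin} removed the logarithm and found the least possible order of $|A^n|$ for each $n$. Similar inequalities are now known for free products and limit groups \cite{Button}, hyperbolic groups \cite{DS}, Burnside groups \cite{CS}, and mapping class groups \cite{Kerr}. Their proofs rest on cancellation of words or on actions on hyperbolic spaces.

Behind these results lies the inverse problem with which \cite{Razborov} begins: what must a set look like if its products collide often? For two factors, and for the free group itself, Haagerup's inequality \cite{Haagerup} limits the collisions in terms of the lengths of the words. Saks and Yehuda \cite{SY} proved that $|AB|\ge|A||B|/(4(n+k)+1)$ for subsets of the balls of radii $n$ and $k$, and $K(A,B,C)$ is bounded when $A$ is a sphere \cite{NT}. Breuillard and Jacob\'e de Naurois \cite{BJ} established the one percent property for free groups, which ties a large convolution norm to concentration on a coset of a cyclic subgroup.

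We give an answer that applies in every group. It needs no metric and no relation between the sizes of the sets, and it takes effect as soon as $K(A,B,C)$ exceeds a constant.

\begin{theorem}
There is an absolute constant $D$ with the following property. If $K=K(A,B,C)>0$ and $0<\varepsilon<1$, then $A$ has a subset $S$ such that
$$
|S|\ge(1-\varepsilon)K\qquad\text{and}\qquad\beta_G(H_S)\le\frac{D}{\varepsilon^8K}.
$$
\end{theorem}

Theorem 1 says nothing when $\bt(G)=0$. At the price of a logarithmic factor, we can control the subgroup itself, whatever the ambient group, and keep the collisions as well.

\begin{theorem}
If $K=K(A,B,C)>0$, then there are $S\subseteq A$, $B'\subseteq B$, $C'\subseteq C$ such that $K(S,B',C')\ge K/2$ (so $|S|\ge K/2$) and every free probability measure preserving action of $H_S$ has cost at most $1+O\bigl(\log^6(2|A|)/K\bigr)$. In particular, $\bt(H_S)=O\bigl(\log^6(2|A|)/K\bigr)$.
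\end{theorem}

A torsion-free group $G$ satisfies the \emph{Atiyah conjecture} if the $\ell^2$-kernel of every matrix over $\mathbb ZG$ has integer dimension. All locally indicable groups, and so all free groups, do \cite{JL}. Call a coset $Hg$ \emph{rigid} if $H$ is finitely generated and $\beta_G(H)=0$. In a free group, the rigid cosets are the cosets of cyclic subgroups (Lemma~3).

\begin{corollary}
Let $G$ be torsion-free and satisfy the Atiyah conjecture.

{\rm 1)} If $A$ has at most $M$ elements in each rigid coset, then $K(A,B,C)\le M'$ for all $B$ and $C$, where $M'=M+O(M^{7/8})$. Hence
$$
|AB|\ge|A||B|/M'\qquad\text{and}\qquad|A^n|\ge|A|^n/(M')^{n-1}.
$$

{\rm 2)} If a probability measure $\mu$ gives mass at most $\delta\le1$ to each rigid coset, then $\|\lambda(\mu)\|=O\bigl(\sqrt\delta\,\log(2/\delta)\bigr)$.
\end{corollary}

Recall that $G$ has \emph{rapid decay} if, for some polynomial $p$,
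$$
\|\lambda(f)\|\le p(r)\|f\|_2
\eqno(*)
$$
whenever $f$ is supported in the ball of radius $r$. The next statement is a cohomological analogue of the theorem of Dru\c tu and Sapir on relatively hyperbolic groups \cite{DrS}.

\begin{corollary}
Suppose that the nonzero values of $\bt$ on finitely generated subgroups of $G$ are bounded away from zero (for instance, $G$ is locally indicable). Then $G$ has rapid decay if and only if $(*)$ holds, with one polynomial and the word metric of $G$, for all $f$ supported in finitely generated subgroups with $\bt=0$.
\end{corollary}

Let us see that Theorem 1 and Corollary 1 are sharp. We cannot ask for $|S|>K$, since $K$ can equal $|A|$. To see that the order $1/K$ is correct, take $G=(U*V)\times R$, where $|U|=|V|=3$ and $R$ is finite, and put $A=UV\times R$. Let $B=B_0\times R$, where $B_0$ is a union of four cosets $Vg$ whose stars form a subtree of the Bass--Serre tree. Then $|B_0|=12$, $|UB_0|=27$, and $K=K(A,B,AB)=4|R|$. If $|S|>\frac34K$, then $S$ projects onto at least four elements of $UV$. So $H_S$ projects onto $U*V$, and Lemma~3 gives $\beta_G(H_S)\ge\bt(U*V)/|R|=4/(3K)$.

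In the free group on $x,y$, the set $A=\{x^iy^j:1\le i\le k,\ 1\le j\le M\}$ with $k\le M$ satisfies the condition of Corollary 1, and $|AB|/|B|\to|A|/M$ as $B$ runs over long intervals in $\langle y\rangle$. The sphere of radius $n$ meets each coset of a cyclic subgroup at most twice, and its uniform measure has norm $(1+n/2)3^{-n/2}$. So the logarithm in Corollary 1 is needed. In free groups our bound for $|A^n|$ improves on Safin's when $M=o(\sqrt{|A|})$, but it does not replace his bound when $M$ is large.

Theorem 2 can be used with no geometric information about the group. For example, a nonabelian finitely generated subgroup of a free pro-$p$ group has $\bt\ge1$, by Schreier's formula and \cite{LO} (compare \cite{BR}). Therefore $|AB|\ge|A||B|/\bigl(2M+O(\log^6(2|A|))\bigr)$ in a free pro-$p$ group, where $M$ is the largest number of elements of $A$ in a coset of an abelian subgroup.

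The earlier result closest in method is Slutsky's criterion \cite{Slutsky}: a group has fixed price one if $|F_nYF_n^{-1}|/|F_n|^2\to0$ for a symmetric generating set $Y\ni e$ and some finite sets $F_n$. As in that paper, we mark a random set of points so sparse that few edges join two marked points. Here no generating set is given, and the main task is to find the subgroup. We do this by percolation in the links of a triangle complex, the graphs that also appear in \.Zuk's criterion \cite{Zuk}. Isoperimetric consequences of $\bt>0$ were found in \cite{LPV}, and the subgroups on which $\ell^2$-cohomology vanishes were studied by Peterson and Thom \cite{PT}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Auxiliary lemmata}

Our random sets, subspaces and operators are measurable functions of independent, identically distributed labels on the elements of $G$. We call them \emph{invariant} if they are equivariant under left translations. For a finite set $E$ and a uniformly bounded invariant random operator $N$ on $\ell^2(G\times E)$, put
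$$
\tr N=\E\sum_{x\in E}\langle N\delta_{(e,x)},\delta_{(e,x)}\rangle.
$$
The \emph{dimension} of an invariant random closed subspace $W$ is the trace of the orthogonal projection $\pi_W$ onto it.

Let $\Lambda$ be a finite bipartite graph with sides $P$, $Q$ and no isolated vertices. Its \emph{conductance} is the least ratio, over partitions of the vertices into two nonempty parts, of the number of edges between the parts to the smaller of their degree sums. Its \emph{gap} is $\gamma=1-s_2^2$, where $s_2$ is the second singular value of the $P\times Q$ matrix with entries $(\deg p\deg q)^{-1/2}$ at the edges and $0$ elsewhere ($s_2=0$ if a side has one vertex). The gap is symmetric in $P$ and $Q$, and it is positive exactly when $\Lambda$ is connected. It is the largest $\gamma\le1$ such that, for all $\varphi\colon P\to\mathbb R$,
\begin{equation}\label{gap}
\sum_{q\in Q}V_q(\varphi)\ge\gamma\min_x\sum_{p\in P}\deg p\,(\varphi(p)-x)^2,
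\quad V_q(\varphi)=\min_x\sum_{p\sim q}(\varphi(p)-x)^2.
\end{equation}

We shall need four known facts.

\begin{lemma0}
{\rm 1) (See \cite{Gaboriau}, \cite[\S5]{AL}.)} The functional $\tr$ is a positive trace. If $N$ is a uniformly bounded invariant random operator between spaces as above, then $\dim W=\dim(W\cap\ker N)+\dim\overline{NW}$.

{\rm 2) (\cite{AW}, \cite[Corollaire 3.23]{Gaboriau}.)} Suppose that an infinite finitely generated group $H$ is the vertex set of a connected invariant random graph, oriented so that on average at most $x$ edges start at $e$. Then every free probability measure preserving action of $H$ has cost at most $x$, and $\bt(H)\le x-1$.

{\rm 3) (Cheeger's inequality \cite[Chapter 2]{Chung}.)} A bipartite graph of conductance $\Phi$ has gap at least $\Phi^2/2$.

{\rm 4) (\cite[Theorem 1.1]{Tropp}.)} Let $N_i$ be finitely many independent random symmetric $n\times n$ matrices with $0\le N_i\le xI$ and $\sum\E N_i\ge yI$. Then $\sum N_i\ge\frac y2I$ with probability at least $1-n\exp(-y/(8x))$.
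\end{lemma0}

Let $\cD$ be the space of functions $u\colon G\to\mathbb C$ such that $g\mapsto u(gx)-u(g)$ belongs to $\ell^2G$ for every $x\in G$. These differences are exactly the cocycles of $G$ in the right regular representation. For a finite family $Y$ generating a subgroup $H$, define $\partial u\in\ell^2(G\times Y)$ by $\partial u(g,y)=u(gy)-u(g)$. Then
$$
\beta_G(H)=\dim\overline{\partial\cD}-\dim\overline{\partial\ell^2G}.
$$

Let $\Gamma_S$ be the graph on $G\times\{1,2\}$ with an edge $(g,a)$ from $(g,1)$ to $(ga,2)$ for each $g\in G$ and $a\in S$. For a function $\xi$ on the vertices of an oriented graph, put $d\xi(v\to w)=\xi(w)-\xi(v)$. We regard the elements of $\cD$ as functions of a vertex that ignore its second coordinate. In $\ell^2(G\times S)$, put
$$
\cB_S=\overline{d\ell^2},\qquad\cZ_S=\overline{d(\ell^2+\cD)},\qquad\cH_S=\cZ_S\ominus\cB_S .
$$
Then
\begin{equation}\label{dimH}
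\dim\cH_S=\beta_G(H_S).
\end{equation}
Indeed, fix $a_0\in S$, take $Y=Sa_0^{-1}$, and define $N\omega(g,y)=\omega(g,ya_0)-\omega(gy,a_0)$. We have $Nd\xi=\partial(\xi(\cdot,1))$. The kernel of $N$ consists of the functions of an edge that depend only on its terminal vertex, so it lies in $\cB_S$. Now apply Lemma 0(1) to $\cZ_S$ and to $\cB_S$.

The next lemma says that removing a small part of the edges of $\Gamma_S$ destroys at most about half of $\cH_S$.

\begin{lemma}
Let $\Delta$ be an invariant random set of edges of $\Gamma_S$ which misses each edge with probability at most $\frac1{200}$. Then the space $W=\{h\in\cH_S:1_\Delta h\in\overline{1_\Delta\cB_S}\}$ satisfies
$$
\dim W\le\tfrac12\beta_G(H_S)+128/|S|.
$$
\end{lemma}

\noindent\textbf{Proof.}
Put $s=|S|$. Start with all the vertices and the edges of $\Delta$. In successive rounds, delete all vertices of current degree less than $s/4$, together with their edges. Let $V'$ and $\Delta'$ be the vertices and edges that are never deleted. Each vertex $v\in V'$ has degree $\deg'v\ge s/4$ in $\Delta'$.

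Let $\sigma_i$ be the probability that $(e,i)$ is deleted, and let $\sigma=\sigma_1+\sigma_2$. Charge each deleted edge to the endpoint that caused its deletion (to the initial one if both did). A deleted vertex receives fewer than $s/4$ charges. By invariance,
$$
\frac{s\sigma}2\le s\max(\sigma_1,\sigma_2)\le\sum_{a\in S}\PP\bigl((e,a)\notin\Delta'\bigr)\le\frac s{200}+\frac{s\sigma}4 .
$$
So $\sigma\le\frac4{200}$, and $\Delta'$ misses each edge with probability at most $\frac1{200}+\sigma\le\frac1{40}$.

The adjacency operator $N$ of $\Delta'$ on $\ell^2(V')$ has $\tr N^2\le2s$. Hence its spectral subspace $U$ for $(-\infty,s/8]$ has codimension at most $128/s$ in $\ell^2(V')$. For $\xi\in U$, extended by zero,
$$
\|1_{\Delta'}d\xi\|^2=\sum_v\deg'v\,|\xi(v)|^2-\langle N\xi,\xi\rangle\ge\frac s8\|\xi\|^2\ge\frac1{16}\|d\xi\|^2 .
$$
Thus $1_{\Delta'}dU$ is closed, and it has codimension at most $128/s$ in $\overline{1_{\Delta'}d\ell^2(V')}=\overline{1_{\Delta'}\cB_S}$. Consequently, $W'=\{h\in W:1_{\Delta'}h\in1_{\Delta'}dU\}$ has codimension at most $128/s$ in $W$.

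Let $J$ be multiplication by $1-1_{\Delta'}$. Take $h\in W'$ and write $h'=1_{\Delta'}h=1_{\Delta'}d\xi$ with $\xi\in U$. Since $h\perp d\xi$,
$$
\|h'\|^2=\langle h',d\xi\rangle=-\langle Jh,d\xi\rangle\le4\|Jh\|\,\|h'\| .
$$
So $\|h\|^2\le17\|Jh\|^2$ on $W'$, that is, $\pi_{W'}\le17\pi_{W'}J\pi_{W'}$. Therefore
$$
\dim W'\le17\tr(J\pi_{W'}J)\le17\tr(J\pi_{\cH_S}J)\le\tfrac{17}{40}\dim\cH_S,
$$
where the last step uses that $\cH_S$ is not random. It remains to apply \eqref{dimH}.\qed

\medskip

Suppose that some vertices of a graph are marked. Two vertices (marked or not, and possibly equal) are \emph{tied} if each has a marked neighbour and all the marked neighbours of both lie in one component of the subgraph induced on the marked vertices. This relation is symmetric and transitive.

A bipartite graph with sides $P$, $Q$ and $T>0$ edges is \emph{balanced} if, for every $\sigma$, a set forming a fraction $\sigma$ of one side meets at most $\sqrt\sigma\,T$ edges. We assign the \emph{rate} $r(u)=|Q|/T$ to each $u\in P$ and the rate $r(u)=|P|/T$ to each $u\in Q$.

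\begin{lemma}
Let the vertices of a balanced graph be marked independently.

{\rm 1)} Let each $u$ be marked with probability $1-\exp(-tr(u))$, and let $\rho_t(u,v)$ be the probability that $u$ and $v$ are not tied. For $L\ge2$, the average of $\rho_t(p,q)$ over all edges $pq$ and all $t\in[L,2L]$ is at most $6L^{-1/4}$.

{\rm 2)} There is an absolute constant $D_1$ with the following property. Let $l\ge\log_2(2|P|)$, let the conductance be at least $1/(14l)$, and let each $u$ be marked with probability $\min(1,tr(u))$, where $t=D_1l^3$. Then, with probability at least $1-|P|^{-2}$, any two vertices of $P$ are tied.
\end{lemma}

We postpone the proof of Lemma 2 to Section 5.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the theorems}

Both proofs use the same construction. Call a triple $(A,B,C)$ \emph{tight} if $T=T(A,B,C)>0$ and passing to nonempty subsets does not increase $K=K(A,B,C)$. Given a tight triple, let $X$ be the graph on $G\times\{1,2,3\}$ with the edges
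$$
(g,1)\to(ga,2),\qquad(g,2)\to(gb,3),\qquad(g,1)\to(gc,3),
$$
where $a\in A$, $b\in B$, $c\in C$. We call them $A$-, $B$- and $C$-edges. The \emph{type} of a vertex is its second coordinate, and its \emph{link} is the subgraph induced on its neighbours.

The link of $(g,1)$ consists of $B$-edges. It is a copy of the graph $\Lambda_1$ with sides $A$, $C$ and an edge between $a$ and $c$ for each solution of $ab=c$; here $a$ stands for $(ga,2)$ and $c$ for $(gc,3)$. The link of $(g,2)$ consists of $C$-edges. It is a copy of the analogous graph $\Lambda_2$ with sides $A$, $B$; here $a$ stands for $(ga^{-1},1)$ and $b$ for $(gb,3)$. By tightness, $\Lambda_1$ and $\Lambda_2$ are balanced.

Give the vertices of types 1, 2, 3 the rates $|B|/T$, $|C|/T$, $|A|/T$. These agree with the rates in $\Lambda_1$ and in $\Lambda_2$. Mark the vertices of $X$ independently as in either part of Lemma 2, so that $u$ is marked with probability at most $tr(u)$. Call a $B$-edge or a $C$-edge \emph{marked} if both its ends are marked. The expected number of marked edges starting in $\{e\}\times\{1,2\}$ is at most
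\begin{equation}\label{few}
|B|\cdot\frac{t|C|}T\cdot\frac{t|A|}T+|C|\cdot\frac{t|B|}T\cdot\frac{t|A|}T=\frac{2t^2}K .
\end{equation}

\medskip
\noindent\textbf{Proof of Theorem 1.}
Increasing $K$ only strengthens the conclusion, so we may assume that the triple is tight. Put $L=(19200/\varepsilon)^4$, and write $\rho^1$, $\rho^2$ for the functions $\rho_t$ of $\Lambda_1$, $\Lambda_2$. By Lemma 2(1), we can fix $t\in[L,2L]$ so that the average of $\rho^1(a,c)+\rho^2(a,b)$ over all solutions is at most $12L^{-1/4}=\varepsilon/1600$.

We first choose $S$. Call a solution \emph{good} if this sum is at most $\frac1{800}$. There are at least $(1-\varepsilon/2)T$ good solutions; let $n(a)$ of them begin with $a$. For arbitrary $b\in B$ and $c\in C$, put
$$
S(b,c)=\bigl\{a\in A:\rho^1(a,c)\le\tfrac1{800},\ \rho^2(a,b)\le\tfrac1{800}\bigr\}.
$$
If $(a,b,c')$ and $(a,b',c)$ are good solutions, then $a\in S(b,c)$. Hence
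$$
\sum_{b,c}|S(b,c)|\ge\sum_an(a)^2\ge(1-\varepsilon/2)^2\,T^2/|A| .
$$
So some $S=S(b,c)$ has $|S|\ge(1-\varepsilon/2)^2K$, which is at least $(1-\varepsilon)K$ and at least $K/4$.

Fix $a_0\in S$. Let $\Delta$ consist of the edges $(g,a)$ of $\Gamma_S\subseteq X$ such that $a$ and $a_0$ are tied both in the link of $(g,1)$ and in the link of $(ga,2)$. By transitivity, $\Delta$ misses each edge with probability at most $\frac4{800}$. So Lemma 1 applies to $\Delta$; let $W$ be the space defined there.

Let $\cZ$ be the closure of $d(\ell^2+\cD)$ in the $\ell^2$-space of the edges of $X$. Each $\omega\in\cZ$ has zero sum, with the usual signs, along every closed path. Let $\cZ_0$ consist of the $\omega\in\cZ$ that vanish on all marked edges. By \eqref{few}, it has codimension at most $2t^2/K$ in $\cZ$.

For a vertex $v$ of type 1 or 2, let $z(v)$ be the first marked neighbour of $a_0$ in the link of $v$, with respect to fixed orders on $B$ and $C$. If it exists, it is a vertex of type 3 adjacent to $v$. Given $\omega\in\cZ_0$, put $\xi(v)=-\omega(v\to z(v))$, or $\xi(v)=0$ if $z(v)$ does not exist. Clearly, $\xi\in\ell^2$.

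Let $v\to w$ be an edge $(g,a)$ of $\Delta$. In the link of $v$, as in the link of $w$, the neighbours of $a$ are the common neighbours of $v$ and $w$. By the definition of $\Delta$, one of them is marked and is joined both to $z(v)$ and to $z(w)$ by paths of marked edges. Summing $\omega$ along the resulting closed path through $v$, $w$, $z(w)$, $z(v)$, we get $\omega(v\to w)=\xi(w)-\xi(v)$. Thus $\omega=d\xi$ on $\Delta$.

Let $N\colon\cZ\to\cH_S$ be restriction to $\Gamma_S$ followed by orthogonal projection. It has dense image. Since $N\omega$ differs from the restriction of $\omega$ by an element of $\cB_S$, we have just shown that $N\cZ_0\subseteq W$. By Lemma 0(1), \eqref{dimH} and Lemma 1,
$$
\beta_G(H_S)-\frac{2t^2}K\le\dim W\le\frac12\beta_G(H_S)+\frac{512}K .
$$
Hence $\beta_G(H_S)\le(16L^2+1024)/K=O(\varepsilon^{-8}/K)$.\qed

\medskip
\noindent\textbf{Proof of Theorem 2.}
Put $l=\log_2(2|A|)$ and $\eta=1/(2l)$, so that $|A|^{2\eta}\le2$. Choose nonempty subsets $S$, $B'$, $C'$ that maximize $K(S,B',C')|S|^{-2\eta}$ and, subject to this, minimize $|B'|+|C'|$. Then $K(S,B',C')\ge K/2$. From now on we denote the new sets by $A$, $B$, $C$ and their parameters by $T$, $K$, keeping $l$ and $\eta$ unchanged. Subsets of relative sizes $x$, $y$, $z$ in $A$, $B$, $C$ support at most
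\begin{equation}\label{ext}
x^{1/2+\eta}\,y^{1/2}\,z^{1/2}\,T
\end{equation}
solutions. In particular, the triple is tight.

Let us estimate the conductance of $\Lambda_1$ and $\Lambda_2$. Split the vertices of either graph into two nonempty parts. Let $\tau_1\le\tau_2$ be the fractions of the edges lying inside the parts, and let $\phi=1-\tau_1-\tau_2$. With $\alpha=1/(1+\eta)$, the bound \eqref{ext} and H\"older's inequality give $\tau_1^\alpha+\tau_2^\alpha\le1$. As $\tau_1\le\frac12$ and $\eta\le\frac12$,
$$
\phi\ge\tau_1^\alpha-\tau_1\ge(2^{1-\alpha}-1)\tau_1\ge\eta\tau_1/3 .
$$
So $\phi/(2\tau_1+\phi)\ge\eta/7$, and the conductance is at least $1/(14l)$.

Next we move the three sets into $H=H_A$. The graph with sides $B$, $C$ and an edge for each solution is connected. Otherwise it splits into two parts with no edges between them, and \eqref{ext} gives $1\le\sqrt{y_1z_1}+\sqrt{y_2z_2}\le1$ for their relative sizes. Then equality holds in \eqref{ext} for each part, contrary to the minimality of $|B|+|C|$. Two elements of $C$ with a common neighbour lie in one right coset of $H$, so all of $C$ does. Take a solution $a_0b_0=c_0$ and replace $A$, $B$, $C$ by $Aa_0^{-1}$, $a_0Bc_0^{-1}$, $Cc_0^{-1}$. This preserves the solutions. Now $e\in A$, the set $A$ generates $H$, and $C\subseteq H$; also $B\subseteq A^{-1}C\subseteq H$. A finite group has cost less than 1 and $\bt=0$, so let $H$ be infinite.

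Build $X$ over $H$ and mark its vertices as in Lemma 2(2). Say that a vertex of type 1 or 2 \emph{fails} if some two elements of $A$ are not tied in its link. This has probability at most $|A|^{-2}$. Forgetting the types, form an invariant random graph on $H$ from the following edges:

(i) all marked edges;

(ii) an edge from each $g$ to $z(g)$, where $(z(g),3)$ is the first marked common neighbour of $(g,1)$ and $(g,2)$, if there is one;

(iii) the edge from $g$ to $ga$, where $a\in A$, whenever $(g,1)$ or $(ga,2)$ fails.

\noindent
If neither $(g,1)$ nor $(ga,2)$ fails, then these vertices have a marked common neighbour, and marked edges join it both to $z(g)$ and to $z(ga)$. So $g$ is connected to $ga$ in all cases, and the graph is connected. By \eqref{few} and the inequality $K\le|A|$, the expected number of edges starting at $e$ is at most
$$
\frac{2t^2}K+1+\frac2{|A|}=1+O(l^6/K).
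$$
Lemma 0(2) finishes the proof.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the corollaries}

The two lemmata of this section are standard in substance; compare \cite{PT} for the first and \cite{BL} for the second.

\begin{lemma}
Let $H$ be a finitely generated subgroup of $G$.

{\rm 1)} If $R$ is a finite group and $\widetilde H\le G\times R$ projects onto $H$, then $\beta_{G\times R}(\widetilde H)\ge\beta_G(H)/|R|$.

{\rm 2)} If $G$ is torsion-free and satisfies the Atiyah conjecture, then $\beta_G(H)$ is an integer.

{\rm 3)} If $G$ is free, then $\beta_G(H)=0$ if and only if $H$ is cyclic.
\end{lemma}

\noindent\textbf{Proof.}
1) Averaging over $R$ commutes with $\partial$ and preserves $\cD$ and $\ell^2$. So the $R$-invariant part of $\overline{\partial\cD}\ominus\overline{\partial\ell^2}$ is the corresponding space for $G$ and $H$. Its dimension over $G\times R$ is $\beta_G(H)/|R|$.

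2) Record a cocycle by its values on a finite generating set of $G$. The space of all cocycles, and the space of those vanishing on $Y$, are then decreasing intersections of kernels of matrices over $\mathbb ZG$. Their dimensions are integers, and the difference is $\dim\overline{\partial\cD}$. The dimension of $\overline{\partial\ell^2G}$ is $0$ or $1$.

3) A cyclic group has $\bt=0$. If $H$ is not cyclic, it is nonamenable, so $\partial\ell^2G$ is closed. Then $\beta_G(H)=0$ would make every cocycle bounded on $H$. But if $x_1,\dots,x_m$ is a basis of $G$, the cocycles with $c_i(x_i)=\delta_e$ and $c_i(x_j)=0$ for $j\ne i$ satisfy $\sum_i\|c_i(g)\|^2=|g|$, the word length of $g$.\qed

\medskip

For a probability measure $\mu$, let $T_\mu(B,C)$ be the sum of $\mu(cb^{-1})$ over $b\in B$, $c\in C$.

\begin{lemma}
If $0<\tau\le1$ and $T_\mu(B,C)^2\le\tau|B||C|$ for all $B$ and $C$, then $\|\lambda(\mu)\|\le\sqrt\tau\,\bigl(1+\frac12\ln\frac1\tau\bigr)$.
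\end{lemma}

\noindent\textbf{Proof.}
Take nonnegative finitely supported unit vectors $\varphi,\psi\in\ell^2G$, and put $B_s=\{\varphi>s\}$, $C_s=\{\psi>s\}$. Then
$$
\langle\lambda(\mu)\varphi,\psi\rangle=\int_0^\infty I(x)\,dx,\qquad\text{where}\quad I(x)=\int_0^\infty T_\mu(B_s,C_{xs})\,s\,ds .
$$
We have $\int s|B_s|\,ds=\frac12$ and $\int s|C_{xs}|\,ds=\frac1{2x^2}$. The bound $T_\mu(B,C)\le\min(|B|,|C|)$, the hypothesis and the Cauchy--Schwarz inequality give $2I(x)\le\min(1,\sqrt\tau/x,1/x^2)$. Integration over $x$ yields the result.\qed

\medskip
\noindent\textbf{Proof of Corollary 1.}
1) Let $K=K(A,B,C)>0$ and $\varepsilon=(2D/K)^{1/8}$. If $\varepsilon<1$, Theorem 1 gives a set $S$ with $\beta_G(H_S)\le\frac12$. By Lemma 3(2), $S$ lies in a rigid coset, so $M\ge(1-\varepsilon)K$. The last inequality is trivial if $\varepsilon\ge1$. Thus $K\le M+O(K^{7/8})$, whence $K\le M+O(M^{7/8})$. Taking $C=AB$, and then $B=A^{n-1}$, gives the remaining bounds.

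2) By approximation in $\ell^1$, we may assume that $\mu(a)=n_a/n$ with integers $n_a$. Single points are rigid cosets, so $\max n_a\le\delta n$. Let $R$ be a cyclic group of order $\max n_a$, and let $\widetilde A\subseteq G\times R$ have $n_a$ elements above each $a$. For any $B$ and $C$,
$$
K=K(\widetilde A,B\times R,C\times R)=\frac{n\,T_\mu(B,C)^2}{|B||C|}.
$$
If $K>0$, apply Theorem 1 in $G\times R$ with $\varepsilon=\frac12$, and let $S$ be the projection to $G$ of the resulting set. If $\beta_G(H_S)=0$, then $K/2\le n\mu(S)\le\delta n$. Otherwise Lemma 3 gives $256D/K\ge1/|R|\ge1/(\delta n)$. In both cases $T_\mu(B,C)^2=O(\delta|B||C|)$. Now use Lemma 4, or the bound $\|\lambda(\mu)\|\le1$ if $\delta$ is not small.\qed

\medskip
\noindent\textbf{Proof of Corollary 2.}
Only sufficiency needs proof. Let $A$ lie in the ball of radius $r$, so that $\log|A|$ is at most linear in $r$. Apply Theorem 2 to a triple $(A,B,C)$ with $K>0$. If $\bt(H_S)\ne0$, then $K$ is at most a constant times $(r+1)^6$. If $\bt(H_S)=0$, take $a_0\in S$. The set $Sa_0^{-1}$ lies in $H_S$ and in the ball of radius $2r$, so
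$$
K/2\le K(S,B',C')\le\|\lambda(1_S)\|^2/|S|\le p(2r)^2 .
$$
Hence $K(A,B,C)$ is bounded by a polynomial in $r$. Lemma 4, applied to the uniform measure on $A$, gives a polynomial $p_1$ with $\|\lambda(1_A)\|\le p_1(r)\sqrt{|A|}$ for all such $A$.

Finally, let $f$ be supported in the ball, and let $f_1\ge\dots\ge f_n>f_{n+1}=0$ list the values of $|f|$ on its support. Decomposing $|f|$ into level sets, we get
$$
\|\lambda(f)\|\le p_1(r)\sum_i(f_i-f_{i+1})\sqrt i\le p_1(r)\sum_i\frac{f_i}{\sqrt i}\le p_1(r)\sqrt{1+\ln n}\,\|f\|_2 ,
$$
and $\ln n$ is at most linear in $r$.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Lemma 2}

The definition of a balanced graph, applied to $P\setminus\{p\}$, gives $T-\deg p\le T\sqrt{1-1/|P|}$. Hence, and by symmetry,
\begin{equation}\label{deg}
\deg p\ge\frac T{2|P|},\qquad\deg q\ge\frac T{2|Q|}\qquad(p\in P,\ q\in Q).
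\end{equation}
So the neighbours of any vertex have total rate at least $\frac12$.

For the first assertion, let marks arrive at each vertex $u$ as an independent Poisson process of rate $r(u)$. Let $\Pi_t$ be the multiset of marks present at time $t$. Call a vertex \emph{pivotal} if it is unmarked and has neighbours in at least two components of the marked subgraph. Let $f_t(u)$ be the probability that $u$ is pivotal for $\Pi_t$, and let $F_t$ be the sum of the averages of $f_t$ over $P$ and over $Q$. The following count of mergers is a vertex analogue of the sampling lemma of Karger, Klein and Tarjan \cite{KKT}.

\begin{lemma}
$\int_0^\infty F_t\,dt\le4$.
\end{lemma}

\noindent\textbf{Proof.}
Let $k(t)$ be the expected number of components of the marked subgraph. A new mark creates a component only if its vertex has no marked neighbour, which has probability at most $\exp(-t/2)$. A new mark at a pivotal vertex lowers the number of components by at least one. Each side has total rate $n=|P||Q|/T$, so
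$$
k'(t)\le2n\exp(-t/2)-nF_t .
$$
Since $k(0)=0$ and $k(t)\ge0$, integration gives the claim.\qed

\medskip
\noindent\textbf{Proof of the first assertion of Lemma 2.}
Let $pq$ be an edge and $t\ge2$. Suppose that both $p$ and $q$ have marked neighbours, $p$ is not pivotal for $\Pi_t$, and $q$ is not pivotal for $\Pi_t+p$. Then marking $p$ and afterwards $q$ merges no components, and yet it connects all the marked neighbours of $p$ and $q$. So $p$ and $q$ were already tied. Thus
$$
\rho_t(p,q)\le2\exp(-t/2)+f_t(p)+\PP(q\text{ is pivotal for }\Pi_t+p).
$$
Fix $q$, and let $\nu$ be the number of marks on its neighbours. It is a Poisson variable with mean $m\ge t/2\ge1$. Any Poisson variable $\zeta$ satisfies $\E[\zeta\varphi(\zeta)]=\E\zeta\cdot\E\varphi(\zeta+1)$. Applying this at each neighbour of $q$, we see that the average of the last term over $p\sim q$ equals
$$
\frac1m\,\E\bigl[\nu\cdot1_{\{q\text{ is pivotal for }\Pi_t\}}\bigr]\le\frac{\sqrt{m^2+m}}m\sqrt{f_t(q)}\le\sqrt{2f_t(q)} .
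$$

Let $\varphi$ be a function from one side to $[0,1]$, and let $\sigma(s)$ be the fraction of this side on which $\varphi>s$. As the graph is balanced, the average of $\varphi$ over the edges is at most $\int_0^1\sqrt{\sigma(s)}\,ds$, which is at most the square root of the average of $\varphi$ over the side. Apply this to $f_t$ on $P$ and to $\sqrt{f_t}$ on $Q$. Each of the two edge averages is at most $F_t^{1/4}$, so the average of $\rho_t$ over the edges is at most $2\exp(-t/2)+3F_t^{1/4}$. By Lemma 5 and concavity, the average of this over $t\in[L,2L]$ is at most
$$
2\exp(-L/2)+3(4/L)^{1/4}\le6L^{-1/4}.\eqno\qed
$$

For the second assertion we thin out one side at a time.

\begin{lemma}
Let a bipartite graph with sides $P$, $Q$ have gap at least $\gamma>0$. Keep each vertex of $Q$ independently with probability $\theta$, where either $\theta=1$ or $\theta\deg p\ge m>0$ for all $p\in P$. With probability at least $1-3|P|\exp(-\gamma m/8)$, the new degrees satisfy $1\le\deg'p\le2\theta\deg p$ for all $p\in P$, and the new graph has gap at least $\gamma/4$.
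\end{lemma}

\noindent\textbf{Proof.}
We may assume that $\theta<1$. By Chernoff's inequality, the degree condition is violated with probability at most $|P|(\exp(-m)+\exp(-m/3))$. Consider the functions $\varphi$ with $\sum\deg p\,\varphi(p)=0$, with the norm $\|\varphi\|^2=\sum\deg p\,\varphi(p)^2$. On this space the quadratic forms $V_q$ from \eqref{gap} satisfy $0\le V_q(\varphi)\le\frac\theta m\|\varphi\|^2$. The sum of $V_q(\varphi)$ over the kept vertices has expectation at least $\theta\gamma\|\varphi\|^2$. By Lemma 0(4), with probability at least $1-|P|\exp(-\gamma m/8)$, this sum is at least $\frac12\theta\gamma\|\varphi\|^2$ for all such $\varphi$. The forms $V_q$ do not change when a constant is added to $\varphi$. So, if the degree condition also holds, then for every $\varphi$
$$
\sum_{q\text{ kept}}V_q(\varphi)\ge\frac{\theta\gamma}2\min_x\sum_p\deg p\,(\varphi(p)-x)^2\ge\frac\gamma4\min_x\sum_p\deg'p\,(\varphi(p)-x)^2 .\eqno\qed
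$$

\medskip
\noindent\textbf{Proof of the second assertion of Lemma 2.}
By Lemma 0(3), the gap is at least $\gamma=1/(392l^2)$. First discard the unmarked vertices of $Q$. By \eqref{deg}, Lemma 6 applies with $\theta=\min(1,t|P|/T)$ and $m=t/2$. If its conclusion holds, then every vertex of $P$ has a marked neighbour, at most $2\theta T\le2t|P|$ vertices of $Q$ remain, and the gap is at least $\gamma/4$.

The degrees of the remaining vertices of $Q$ have not changed. So we can discard the unmarked vertices of $P$ and apply Lemma 6 again, with the sides exchanged and the same $m$. If its conclusion holds, the marked subgraph has positive gap and is therefore connected. Then any two vertices of $P$ are tied. The probability that one of the two steps goes wrong is at most
$$
3|P|\exp(-\gamma t/16)+6t|P|\exp(-\gamma t/64).
$$
Since $\gamma t=D_1l/392$ and $|P|\le2^l$, this is at most $|P|^{-2}$ when $D_1$ is a large enough absolute constant.\qed

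%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
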